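# The Stable Homotopy Types of Milnor Fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite complexes with a self-equivalence become, after an even number of suspensions, the Milnor fiber and the monodromy of a hypersurface singularity. There are exactly three conditions: quasi-unipotence, a condition on the first two Lefschetz numbers, and the vanishing of a cyclotomic ideal class. In particular, we find all the possibilities for the integral vanishing homology with its monodromy, up to a shift of degree.

## Introduction

Let $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$ be a *singular germ*, i.e. a nonzero holomorphic germ with $df(0)=0$. Its Milnor fibration is described up to homotopy by the Milnor fiber $F_f$ and the monodromy $T$. For an isolated singularity, $F_f$ is a bouquet of $n$-spheres [19]. Otherwise the vanishing homology can be spread over many degrees and can have torsion [6], and one would like to know which pairs $(F_f,T)$ occur.

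Most known results are restrictions. The eigenvalues of $T$ are roots of unity by the monodromy theorem, and the Lefschetz number $L(T)$ vanishes by A'Campo [1]. The dimension of the critical locus bounds the connectivity of $F_f$ from below [16]. Dimca and Saito [9] derived from the perversity of vanishing cycles that the groups of lower degree, and their Jordan blocks, are controlled by those at the nearby points. In the opposite direction, Fernández de Bobadilla [10] showed that the complement of any analytic germ has the homotopy type of a Milnor fiber with trivial monodromy, see also [25]. Here we give a complete answer up to suspension.

A *pair* $(K,T)$ is a nonempty finite CW complex with a self-homotopy equivalence. Two pairs are *equivalent* if some homotopy equivalence between them commutes with $T$ up to homotopy. Put $\Lambda=\mathbb Z[T,T^{-1}]$ and $P_m=\Lambda/(T^m-1)$. A $\Lambda$-module is called *quasi-unipotent* if it is finitely generated over $\mathbb Z$ and is killed by some $(T^m-1)^k$. Let $G$ be the Grothendieck group of these modules. Each element of $G$ can be written uniquely as
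$$\textstyle\sum_m k_m[P_m]+c,$$
where $c$ belongs to the subgroup generated by the finite modules. This subgroup appears in the theory of Morse–Smale diffeomorphisms [11], [24]. By Lenstra [17] it is isomorphic to the direct sum of the class groups of the rings $\mathbb Z[\zeta_d,1/d]$, and so it is nonzero. If the homology of $(K,T)$ is quasi-unipotent, we denote by $c(K,T)$ the term $c$ of
$$[K,T]:=\textstyle\sum_j(-1)^j[H_j(K,\mathbb Z)].$$

**0.1. Theorem.** *For a pair $(K,T)$ the following are equivalent.*

*(a) For some $k\ge0$, the suspension $(\Sigma^{2k}K,\Sigma^{2k}T)$ is equivalent to $(F_f,T)$ for a singular germ $f$.*

*(b) The homology of $(K,T)$ is quasi-unipotent, and*
$$L(T)=0,\qquad L(T^2)\in\{0,2\},\qquad c(K,T)=0.$$

*In this case (a) holds for every $k\gg0$, with $f$ a polynomial whose critical locus is a linear subspace.*

The implication (a) $\Rightarrow$ (b) is an integral form of A'Campo's calculation [2], and the condition on $L(T^2)$ also follows from [8]. The point of the theorem is the converse. Apart from (b), there is no restriction on the torsion, the Jordan blocks, the integral structure of the monodromy, or the stable attaching maps of the cells.

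**0.2. Corollary.** *Let $H_j$ $(j\in\mathbb Z)$ be $\Lambda$-modules, almost all zero. There are a singular germ $f$ and an integer $k$ with $\widetilde H_{j+2k}(F_f,\mathbb Z)\cong H_j$ for all $j$, if and only if the $H_j$ are quasi-unipotent and*
$$\textstyle\sum_j(-1)^j\operatorname{tr}(T|H_j)=-1,\quad \sum_j(-1)^j\operatorname{tr}(T^2|H_j)=\pm1,\quad \sum_j(-1)^jc(H_j)=0.$$
*The same holds with rational coefficients, the last condition being omitted. In particular, every quasi-unipotent module is a homology group of some Milnor fiber.*

**0.3. Corollary.** *The zeta functions $\prod_j\det(1-tT|H_j(F_f,\mathbb Q))^{(-1)^j}$ of singular germs are exactly the finite products $\prod_m(1-t^m)^{k_m}$ with $k_m\in\mathbb Z$, $k_1=0$ and $k_2\in\{0,1\}$. A nonempty finite complex has an even suspension homotopy equivalent to the Milnor fiber of a singular germ with homotopically trivial monodromy, if and only if its Euler characteristic is zero.*

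The proof has two independent halves. By a *degeneration* we mean a smooth irreducible quasi-projective variety $X$ with a regular function $u$ such that $Y=u^{-1}(0)$ is a nonempty divisor with simple normal crossings. It has a nearby fiber $\Psi$ with a monodromy $T$, see (1.5). If $u$ is proper, then $\Psi=u^{-1}(\delta)$ for small $\delta\ne0$. We call $(X,u)$ *admissible* if every component of $Y$ has multiplicity at least $3$.

**0.4. Theorem.** *For any admissible degeneration there are a polynomial $f$, singular at $0$ and with linear critical locus, and a Spanier–Whitehead duality*
$$F_f*\Psi\to S^{2N-1}$$
*which is invariant under $T*T$ up to homotopy. In particular, $\widetilde H_j(F_f,\mathbb Z)\cong\widetilde H^{2N-2-j}(\Psi,\mathbb Z)$.*

Here $f$ has the form $h(w)+\sum_iy_ig_i(w)$ with $w\in\mathbb C^N$. The case $h=0$ of this form is the one used in [10]. For the second half, let $G_3\subset G$ be the subgroup generated by the $[P_m]$ with $m\ge3$.

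**0.5. Theorem.** *Let $E$ be a finite spectrum with an automorphism $T$. Assume that its homology is quasi-unipotent and $[P_1]+\sum_j(-1)^j[H_j(E)]\in G_3$. Then for some $r$ there is an admissible degeneration such that the reduced suspension spectrum of $\Psi$ is isomorphic to $\Sigma^{2r}E$, compatibly with $T$.*

This is proved by lifting $E$ to a motivic spectrum over $\mathbb G_m$. The main inputs are Levine's comparison theorem [18] and Thomason's theorem on dense subcategories [26]. Our method gives no bound for $k$ or for the number of variables, and it does not address the realization problem for isolated singularities.

Sect. 1 contains the necessary conditions and some preliminaries. Theorem (0.4) is shown in Sect. 2. We construct the motivic lifting in Sect. 3, and turn it into a degeneration in Sect. 4. Theorem (0.1) and its corollaries are deduced in Sect. 5.

## 1. Necessary Conditions and Preliminaries

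**1.1. The group $G$.** If $[K,T]=\sum k_m[P_m]+c$, then $L(T)=k_1$ and $L(T^2)=k_1+2k_2$. So for a pair with quasi-unipotent homology, (0.1)(b) says that
$$[K,T]\in G_3\quad\text{or}\quad[K,T]\in[P_2]+G_3.\tag{1.1.1}$$

There are two involutions of $G$. The duality $\mathbf R\mathrm{Hom}_{\mathbb Z}(\,\cdot\,,\mathbb Z)$, with the contragredient action, fixes every $[P_m]$. The involution $\epsilon$ given by $T\mapsto-T$ fixes $[P_m]$ for $m$ even, and sends it to $[P_{2m}]-[P_m]$ for $m$ odd.

The *twisted suspension* of $(K,T)$ is $\Sigma K$ with the composition of $\Sigma T$ and the reflection of the suspension coordinate. Its class is $[P_2]-\epsilon[K,T]$, so it exchanges the two cases of (1.1.1). Applied twice, it gives $(\Sigma^2K,\Sigma^2T)$. By the Thom–Sebastiani theorem [23], adding the square of a new variable to $f$ replaces $(F_f,T)$ by its twisted suspension.

**1.2. Proof of (a) $\Rightarrow$ (b) in Theorem (0.1).** By the splitting lemma and (1.1), we may assume that $f$ is the square of a coordinate, or has multiplicity at least $3$. In the first case $[F_f,T]=[P_2]$.

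In the second case, take an embedded resolution $\pi$ factoring through the blow-up of the origin. Then $\pi^{-1}(0)$ is a union of components $E_i$ of the divisor of $f\pi$, with multiplicities $m_i\ge3$. The cohomology of $F_f$ is that of $\pi^{-1}(0)$ with coefficients in $\psi_{f\pi}\mathbb Z$. At a point lying on exactly $s$ components of the divisor, the $j$-th cohomology of the stalk is a sum of $\binom{s-1}{j}$ copies of $P_d$, where $d$ is the greatest common divisor of their multiplicities. So the stalks are quasi-unipotent, and their class in $G$ is zero for $s\ge2$. Using a compatible triangulation and the duality in (1.1), we get
$$[F_f,T]=\textstyle\sum_i\chi(E_i^\circ)[P_{m_i}]\in G_3,$$
where $E_i^\circ$ is the part of $E_i$ lying on no other component. This proves (b).

**1.3. Spectra with an automorphism.** Let $\mathbb S$ be the sphere spectrum. Let $\mathcal C$ be the stable $\infty$-category of $\mathbb S[\mathbb Z]$-modules whose underlying spectrum is finite and whose homology is quasi-unipotent. Let $\mathcal C_{\rm tors}$ be the subcategory of objects with finite homology.

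Since the group $\mathbb Z$ is free, $\mathrm{Map}_{\mathcal C}(E,E')$ is the fiber of the endomorphism $\phi\mapsto T\phi-\phi T$ of $\mathrm{Map}(E,E')$. So every map commuting with $T$ up to homotopy lifts to $\mathcal C$, and an object is determined by its spectrum and the homotopy class of $T$. It also follows that $\mathrm{Hom}_{\mathcal C}\otimes\mathbb Q$ is the Hom in the derived category of the principal ideal domain $\Lambda_{\mathbb Q}$. A pair defines an object of $\mathcal C$, its reduced suspension spectrum.

The class $[E]=\sum(-1)^j[H_j(E)]$ gives an isomorphism
$$K_0(\mathcal C)\cong G.\tag{1.3.1}$$
Indeed, every quasi-unipotent module is a quotient of a $\mathbb Z$-free one, so $G$ is also the Grothendieck group of the $\mathbb Z$-free ones. Realizing these by wedges of spheres gives a section $G\to K_0(\mathcal C)$. Given $E$, we can map such a wedge onto its lowest homology group and pass to the cone. After finitely many steps we reach a wedge of spheres of one dimension. So the section is surjective.

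We also have:

(1.3.2) *The kernel of $K_0(\mathcal C_{\rm tors})\to G$ is generated by the classes of the cones of $\alpha:\mathbb S[\mathbb Z/m]\to\mathbb S[\mathbb Z/m]$, where $m\ge3$ and $\alpha\in\mathbb Z[\mathbb Z/m]$ is invertible over $\mathbb Q$.*

Indeed, by the localization sequence [5] this kernel is the image of $K_1(\mathcal C/\mathcal C_{\rm tors})$. The quotient category consists of the perfect complexes over $\Lambda_{\mathbb Q}$ supported at roots of unity. Its $K_1$ is $\bigoplus_d\mathbb Q(\zeta_d)^*$ by dévissage [22]. This group is generated by the units of the rings $\mathbb Q[\mathbb Z/m]$ with $m\ge3$, and each such unit is a quotient of two elements $\alpha$ as above. The boundary of $\alpha$ is the class of its cone, up to sign.

A strictly full triangulated subcategory $\mathcal T'\subset\mathcal T$ is *dense* if every object of $\mathcal T$ is a direct summand of one of $\mathcal T'$. We will use the following theorem of Thomason ([26], Th. 2.1):

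(1.3.3) *If $\mathcal T$ is essentially small and $\mathcal T'$ is dense, then an object of $\mathcal T$ belongs to $\mathcal T'$ if and only if its class lies in the image of $K_0(\mathcal T')$.*

**1.4. Semialgebraic sets.** We use freely the usual consequences of Hardt's triviality theorem [12]. For a semialgebraic set $S$ and a continuous semialgebraic function $\varrho$, the sets $S\cap\{0<\varrho\le\delta\}$ and $S\cap\{\varrho=\delta\}$ have the same homotopy type, independent of small $\delta$. In a monotone family of compact sets, the inclusions are homotopy equivalences over any interval of triviality. We also need:

(1.4.1) *Suppose a semialgebraic condition on positive numbers $(C,\delta,t)$ holds, for each $(C,\delta)$, whenever $t$ is small enough. Then there is $k$, independent of $C$, such that for each $C$ it holds whenever $t\le\delta^k$ and $\delta$ is small enough.*

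This is because the threshold for $t$ can be taken to be a positive semialgebraic function of $(C,\delta)$, and its order at $\delta=0$ takes only finitely many values. By Hardt's theorem, the condition that an inclusion of semialgebraic families be a homotopy equivalence is semialgebraic in the parameters.

**1.5. Nearby fibers.** Let $(X,u)$ be a degeneration. Let $Y^{\log}$ be the boundary of the real oriented blow-up of $X$ along the components of $Y$. Then $\arg u:Y^{\log}\to S^1$ is a fiber bundle, as one sees by rotating the angular coordinates with a partition of unity [2]. We denote its fiber and monodromy by $(\Psi,T)$. Being semialgebraic, $\Psi$ has finite homotopy type.

The boundary $Y^{\log}$ has a collar preserving $\arg u$. So if $X_C$ $(C\to\infty)$ is an increasing family of compact semialgebraic subsets of $X$ whose interiors cover $Y$, then
$$Y^{\log}\simeq\operatorname*{hocolim}_C\ X_C\cap\{0<|u|\ll1\}\quad\text{over }S^1,\tag{1.5.1}$$
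$$\Psi\simeq\operatorname*{hocolim}_C\ X_C^-,\qquad X_C^-:=X_C\cap\{0<|u|\ll1,\ |u|\le-C\operatorname{Re}u\}.\tag{1.5.2}$$

## 2. From Degenerations to Milnor Fibrations

**2.1. Preparation.** Let $(X,u)$ be admissible. By (1.5.1), a blow-up with center in $Y$ does not change $(\Psi,T)$. Blowing up double intersections, we may assume:

(2.1.1) *The components of $Y$ of multiplicity $3$ are pairwise disjoint.*

By Jouanolou [14], there is a bundle of affine spaces over $X$ whose total space is affine. Passing to it does not change $(\Psi,T)$ either, so we may assume that $X$ is affine.

Let $I=(x_1,\dots,x_k)$ be the ideal of $Y_{\rm red}$. It is invertible, and $I^e\subset(u)\subset I^3$ for some $e$. Choose generators $z_1,\dots,z_n$ of the algebra $\mathcal O(X)$ with $z_j=x_j$ for $j\le k$, and put $z_0=1$. Call a function *linear* if it is a linear combination of $z_0,\dots,z_n$. After adding generators, we may assume that

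- the module of relations among the $x_j$ is generated by relations with linear coefficients;
- $u=\sum c_{abc}(z)x_ax_bx_c$ with linear $c_{abc}$;
- the ideal of $X$ in $\mathbb C^n$ is generated in degree $\le2$.

Let $\mathbb C^N$ be the space of matrices $w=(w_{ji})$, where $1\le j\le k$ and $0\le i\le n$. Write $w_j$ for the $j$-th row. Define
$$\iota:X\to\mathbb C^N,\qquad w_{ji}=x_jz_i.$$
This contracts $Y$ to the origin.

**2.2. The function $f$.** Define cubic forms
$$h_i=\textstyle\sum c_{abc}(w_a)\,w_{b0}\,w_{ci}\quad(0\le i\le n),\qquad h=h_0.$$
Then $h_i\circ\iota=uz_i$. On a matrix $\xi\otimes\zeta$ of rank one we have
$$\zeta_0h_i=\zeta_ih.\tag{2.2.1}$$

Let $q_\nu$ be the following quadratic forms: the $2\times2$ minors of $w$; the equations of $X$, homogenized to degree $2$ and evaluated on each row; and, for each generating relation $\sum c_{ji}z_ix_j=0$, the products of $\sum c_{ji}w_{ji}$ with all the coordinates. Put
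$$\sigma_{jl}=w_{j0}w_{l0}-w_{jl}\qquad(1\le j,l\le k).$$
The $q_\nu$ and the $\sigma_{jl}$ vanish on $\iota(X)$. Let $g=(g_\alpha)$ be the list of all the $h_i$, $q_\nu$, $\sigma_{jl}$ and $w_{ji}^e$. With new variables $y_\alpha$, we define
$$f(w,y)=h(w)+\textstyle\sum_\alpha y_\alpha g_\alpha(w).$$
Since $g$ vanishes only at $w=0$, the critical locus of $f$ is the linear subspace given by $w=0$ and $\sum y_\alpha dg_\alpha(0)=0$.

Let $\mathcal Y$ be the open part of the blow-up of $0\in\mathbb C^N$ where the first column of the direction $[w]$ is nonzero. Let $\rho$ be a local equation of the exceptional divisor. Then:

(2.2.2) *The map $\iota$ lifts to a closed embedding $X\subset\mathcal Y$, whose ideal is generated by the $q_\nu/\rho^2$ and the $\sigma_{jl}/\rho$. The restriction of $\rho$ generates $I$.*

To see this, take for instance the chart $\rho=w_{10}$. The minors give $w/\rho=\xi\otimes z$ with $\xi_1=z_0=1$. The other $q_\nu$ say that $(z,[\xi])$ lies in $\operatorname{Proj}\operatorname{Sym}I=X$, so that $x_j=\xi_jx_1$. Then $\sigma_{jl}/\rho=\xi_j\xi_l(\rho-x_1)$, and (2.2.2) follows.

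For $C>0$ put
$$V_C=\{w\ne0:\ |g(w)|\le-C\operatorname{Re}h(w)\},$$
considered as a germ at the origin. On $V_C$ we have $h\ne0$ and
$$|h|\le|g|\le-C\operatorname{Re}h\le C|h|.\tag{2.2.3}$$
Since $g\circ\iota$ is divisible by $u$, the map $\iota$ sends each $X_C^-$ of (1.5.2) into some $V_{C'}$.

**2.3. Proposition.** *For $C\gg0$, the map $\iota$ induces an isomorphism $H_*(\Psi)\cong H_*(V_C)$.*

*Proof.* By (1.4), the system $H_*(V_C)$ is constant for $C\gg0$. So by (1.5.2) it is enough to find, for each $C$, a homotopy in some $V_{C'}$ which moves $V_C$ into $\iota(X_{C'}^-)$ and fixes the points of $\iota(X)$. Fix $C$. All estimates below are for $w\in V_C$ tending to $0$.

Put $\hat w=w/|w|$. By (2.2.3), the minors of $\hat w$ are $O(|w||h(\hat w)|)$. The minors define the smooth variety of rank one matrices as a scheme. So $\hat w$ is at distance $O(|w||h(\hat w)|)$ from some $\xi\otimes\zeta$. Hence
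$$h(\xi\otimes\zeta)=h(\hat w)(1+O(|w|))\ne0,\qquad h_i(\xi\otimes\zeta)=O(h(\hat w)).$$
Now (2.2.1) gives $\zeta_i=O(\zeta_0)$. Thus $w$ stays in a compact subset of $\mathcal Y$, and we can work in finitely many charts.

Write $h=\rho^3a$. Then (2.2.3) gives
$$q_\nu/\rho^2=O(\rho a),\quad\sigma_{jl}/\rho=O(\rho^2a),\quad h_i/\rho^3=O(a),\quad\rho^e=O(\rho^3a).\tag{2.3.1}$$
By (2.2.2), $w$ approaches a compact subset of $Y$.

Let $\mathcal N$ be the normal bundle of $X$ in $\mathcal Y$. Fix Hermitian metrics on all bundles, and let $\varepsilon>0$. There is a $C^\infty$ splitting $s:\mathcal N\to T\mathcal Y|_X$ such that
$$|a|\cdot\|d\rho\circ s\|<\varepsilon\quad\text{on }Y.\tag{2.3.2}$$
Indeed, the condition is open and convex in $s$, so it suffices to satisfy it at each point $p\in Y$. If $a(p)=0$ there is nothing to do. Otherwise all the components through $p$ have multiplicity $3$, and there is only one by (2.1.1). Then $d\rho$ is nonzero on $T_pX$, and we can arrange $d\rho\circ s_p=0$.

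Take a tubular neighborhood of $X$ with normal derivative $s$. In it, write $w=(p,v)$ with $v\in\mathcal N_p$, and put $w(t)=(p,tv)$ for $0\le t\le1$. By (2.2.2) and (2.3.1), for $w$ close enough to $0$ we have
$$|v|\le c_1|\rho(w)a(w)|,$$
where $c_1$ does not depend on $s$. Therefore $a(w(t))=a(w)(1+O(\rho(w)))$. Moreover
$$\rho(w(t))-\rho(w)=(t-1)\,d\rho_p(sv)+O(|v|^2).$$
So (2.3.2) gives $|\rho(w(t))/\rho(w)-1|\le c_2\varepsilon+o(1)$, with $c_2$ independent of $s$. Choosing $\varepsilon$ small, we obtain
$$|h(w(t))-h(w)|\le|h(w)|/2C.$$
Together with (2.2.3), this gives $-\operatorname{Re}h(w(t))\ge|h(w)|/2C$.

The estimates (2.3.1) also hold at $w(t)$. For the first and the third, the functions change by $O(|v|)=O(\rho a)$. The last one is clear. For the second, $\phi=\sigma_{jl}/\rho$ vanishes at $p$, so that
$$\phi(w(t))=t\phi(w)+O(|v|^2)=O(\rho^2a).$$
Hence $|g(w(t))|=O(h(w))$, and $w(t)\in V_{C'}$ for some $C'$. Finally $w(0)=\iota(p)$, where $p$ stays in a compact set and $u(p)=h(w(0))$. So $p\in X_{C'}^-$ after increasing $C'$. The homotopy fixes the points of $X$, and the assertion follows.

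**2.4. Proof of Theorem (0.4).** Take $\eta=1/C$ small, and consider the neighborhood
$$U=\{|w|<\eta^\kappa,\ |y|<\eta\}.$$
The integer $\kappa$ is chosen first, by (1.4.1), so that $V_{1/\eta}\cup\{0\}$ has its conic structure in $\{|w|\le\eta^\kappa\}$ for all small $\eta$.

The sets $U$ are the sublevel sets of the semialgebraic function $\max(|w|^{1/\kappa},|y|)$. So for small $\eta$, the inclusion
$$F_f\to U\cap\{\operatorname{Re}f>0\}$$
is a homotopy equivalence, where $F_f$ is taken over a positive value and in a much smaller ball. The projection of $U\cap\{\operatorname{Re}f>0\}$ to $\mathbb C^N$ has convex open fibers. Its image is defined by $\operatorname{Re}h+\eta|g|>0$. Thus the projection gives a homotopy equivalence
$$F_f\to\{0<|w|<\eta^\kappa\}\setminus V_C.\tag{2.4.1}$$

We now let the argument vary. Replace $\Psi$ by a finite complex. Choose a continuous family of homotopy equivalences $\phi_\theta$ $(0\le\theta\le2\pi)$ from $\Psi$ to the fiber $\arg u=\theta+\pi$ of $Y^{\log}$, with $\phi_{2\pi}=\phi_0T$. Using a short collar and then $\iota$, we get maps from the cone
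$$\Phi_\theta:c\Psi\to\{|w|<\eta^\kappa\}.$$
They send the vertex to $0$, and, if $C$ was chosen large, the other points into
$$\{w\ne0:\ \arg h=\theta+\pi,\ |g|\le C|h|\}.$$

Let $F_\theta$ be the Milnor fiber over $\delta e^{i\theta}$, in a ball whose radius is less than the distance from $0$ to the bases $\Phi_\theta(\Psi)$. On $F_\theta$ we have $\operatorname{Re}(e^{-i\theta}h)+\eta|g|>0$, while on $\Phi_\theta(c\Psi)$ this expression is $\le0$. So the difference of the $w$-coordinates defines a map
$$F_\theta*\Psi=(F_\theta\times c\Psi)\cup(cF_\theta\times\Psi)\to\mathbb C^N\setminus\{0\},$$
where $cF_\theta$ is mapped radially to the small ball.

For $\theta=0$, this is a duality by (2.4.1), Proposition (2.3) and Alexander duality for the cone $V_C\cup\{0\}$. Letting $\theta$ run from $0$ to $2\pi$, we see that it is homotopic to its composition with $T*T$. This proves Theorem (0.4).

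## 3. Motivic Lifting

**3.1. Notation.** Let $B=\operatorname{Spec}\mathbb C[u,u^{-1}]$, and let $p_m:B_m\to B$ be the covering $u=s^m$. Let $\mathrm{SH}(B)$ be the motivic stable homotopy category, see e.g. [13], [21]. Put
$$S_m=\Sigma^\infty(B_m)_+,\qquad M(v)=M\wedge(S^{-1}\wedge\mathbb G_m)^{\wedge v}\quad(v\in\mathbb Z).$$
Let $\mathcal A$ be the strictly full triangulated subcategory generated by all the $S_m(v)$. Let $\mathcal A_3$ be the one generated by those with $m\ge3$. We do not add direct summands.

Fix a punctured disk $\Delta^*\subset\mathbb C^*$ around $0$, possibly of infinite radius. To a smooth $B$-scheme $U$ we associate the infinite cyclic covering of $U(\mathbb C)|_{\Delta^*}$ defined by $u$. This takes $\mathbb A^1$-projections to equivalences and Nisnevich squares to homotopy pushouts, and it commutes with products with smooth $\mathbb C$-schemes. So it extends to a colimit-preserving functor $R$ from $\mathrm{SH}(B)$ to $\mathbb S[\mathbb Z]$-modules. This is a form of the Betti realization [4]. We have
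$$R(S_m\wedge M)=(\mathbb Z/m)_+\wedge R(M),\qquad R(M(v))=R(M),\qquad R(S_1)=\mathbb S.$$
The restriction $R:\mathcal A\to\mathcal C$ does not depend on the radius.

Levine's theorem ([18], Th. 3) states that for a smooth complex variety $U$ and an integer $q>1$, the realization induces isomorphisms
$$\mathrm{Hom}_{\mathrm{SH}(\mathbb C)}(S^j,(\Sigma^\infty U_+)/q)\cong\pi_j((\Sigma^\infty U(\mathbb C)_+)/q)\qquad(j\in\mathbb Z).\tag{3.1.1}$$
We say that an object is *torsion* if its identity has finite order.

**3.2. Lemma.** *Let $M,M'\in\mathcal A$ with $M$ torsion. For $v\gg0$, the map*
$$R:\mathrm{Hom}(M(-v),M')\to\mathrm{Hom}_{\mathcal C}(RM,RM')$$
*is bijective.*

*Proof.* Let $q>1$ kill $M$. It is enough to show that the map of mapping spectra is an equivalence modulo $q$. We show this for arbitrary $M,M'\in\mathcal A$. By induction on cells, it suffices to treat $\mathrm{Map}(S_m,S_{m'}(v))$ for $v\ge1$.

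For a finite étale map $p$, the functor $p_\sharp$ is left adjoint to $p^*$. It is also right adjoint to it, with counit the projection of $p^*p_\sharp$ to the diagonal summand, see [13]. Under $R$ these become the two adjunctions between induction and restriction for $m\mathbb Z\subset\mathbb Z$. Now $B_m\cong B$, and $p_m^*S_{m'}$ is a sum of objects of the same type. So the first adjunction reduces us to $m=1$, and the second to $m'=1$.

The map is then the realization
$$\mathrm{Map}_{\mathrm{SH}(\mathbb C)}((\mathbb G_m)_+,\mathbf 1(v))\to\mathrm{Map}(S^1_+,\mathbb S),$$
where $\mathbf 1$ is the unit object. Since $\Sigma^\infty(\mathbb G_m)_+=\mathbf 1\oplus\Sigma\mathbf 1(1)$, it remains to consider $\mathrm{Map}(\mathbf 1,\mathbf 1(i))$ for $i=v,v-1$. For $i\ge0$, the object $\mathbf 1(i)$ is a shift of a summand of $\Sigma^\infty(\mathbb G_m^i)_+$. So (3.1.1) applies.

**3.3. Lemma.** *Let $A\in\mathcal C_{\rm tors}$ with $[A]=0$ in $G$. Then $A\cong RM$ for a torsion object $M\in\mathcal A_3$.*

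*Proof.* Let $\mathcal C'$ be the full subcategory of $\mathcal C_{\rm tors}$ consisting of the objects isomorphic to such an $RM$. By (3.2), a morphism between two of them lifts after twisting its source. So $\mathcal C'$ is triangulated. It contains $\mathbb S[\mathbb Z/m]\wedge A_0$ for $m\ge3$ and any finite torsion spectrum $A_0$ with trivial action, since this is $R(S_m\wedge A_0)$.

We show that $\mathcal C'$ is dense. Let $A'\in\mathcal C_{\rm tors}$, with underlying spectrum $A_0$. The ring $\mathrm{End}_{\mathcal C}(A')$ is finite, so $T^m=1$ in it for some $m\ge3$. Then
$$A'\oplus\Sigma A'\cong\operatorname{cone}(T^m-1)\cong\mathbb S[\mathbb Z/m]\otimes_{\mathbb S[\mathbb Z]}A'.$$
Since $A'$ is the cone of an endomorphism of $\mathbb S[\mathbb Z]\wedge A_0$, the last object is the cone of an endomorphism of $\mathbb S[\mathbb Z/m]\wedge A_0$. So it lies in $\mathcal C'$.

The ring $\mathbb Z[\mathbb Z/m]$ acts on $S_m$ by deck transformations. An element $\alpha$ as in (1.3.2) divides a nonzero integer, so its cone on $S_m$ is torsion. Thus all the generators in (1.3.2) lie in $\mathcal C'$, and the assertion follows from (1.3.3).

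**3.4. Jordan blocks.** Let $\lambda$ denote the action of the twist $(1)$ on $K_0(\mathcal A)$. Put $\langle n\rangle=(\lambda^n-1)/(\lambda-1)$ for $n\in\mathbb Z$.

We use a version of Beilinson's construction of the unipotent path space, see [7], §3. For $\emptyset\ne I\subset\{1,\dots,n\}$, let $U_I=\mathbb G_m^I$, viewed over $B$ by $u=\prod_{i\in I}t_i$. Let $U_\emptyset=\emptyset$. These form a cube, with the maps obtained by setting the missing coordinates equal to $1$. Let $J_n$ be $\Sigma^{1-n}$ of the total cofiber of the $\Sigma^\infty(U_I)_+$. Since $U_I\cong B\times\mathbb G_m^{|I|-1}$, we have $J_n\in\mathcal A$ and
$$[J_n]=\textstyle\sum_{i=1}^n(-1)^{i-1}\binom ni(1-\lambda)^{i-1}[S_1]=\langle n\rangle[S_1].$$

The homology of $RJ_n$ is $\Lambda/(T-1)^n$, in degree $0$. Indeed, work over all of $\mathbb C^*$, and replace $U_\emptyset$ by the point $u=1$. The cube of chain complexes is then the $n$-th tensor power over $\Lambda$ of the inclusion $\Lambda\to\operatorname{cone}(T-1:\Lambda\to\Lambda)$. Its total cofiber is $\Lambda[n]$. The map from it to the contribution $\Lambda[n]$ of the added vertex is $\pm(T-1)^n$, and the fiber of this map is the total cofiber of the original cube.

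Next, let $C_d$ be the total fiber of the cube of the $S_{d/e}$, where $e$ runs over the squarefree divisors of $d$. The rational homology of $RC_d$ is $\mathbb Q(\zeta_d)$, in degree $0$. So $C_d\wedge J_n\in\mathcal A$ has rational homology $\Lambda_{\mathbb Q}/\Phi_d^n$, where $\Phi_d$ is the cyclotomic polynomial. Write $\equiv$ for congruence modulo the image of $K_0(\mathcal A_3)$. Then
$$[C_d\wedge J_n]\equiv\langle n\rangle\big(\mu(d)[S_1]+\mu(d/2)[S_2]\big),\tag{3.4.1}$$
where $\mu$ is the Möbius function, and $\mu(d/2)=0$ for odd $d$. Up to sign, the expression in parentheses is one of
$$[S_1],\qquad[S_2]-[S_1],\qquad[S_2],\qquad0.$$

**3.5. Proposition.** *Let $E$ be as in Theorem (0.5). There are $M\in\mathcal A$ and $v\in\mathbb Z$ such that $RM\cong E$ and $M\oplus S_1(v)\in\mathcal A_3$.*

*Proof.* Over $\mathbb Q$, the object $E$ is a sum of shifted modules $\Lambda_{\mathbb Q}/\Phi_{d_i}^{n_i}$. Let $M'$ be the corresponding sum of shifts of the $(C_{d_i}\wedge J_{n_i})(v_i)$, with the $v_i$ to be chosen. By (3.4.1),
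$$[M']\equiv a_1(\lambda)[S_1]+a_2(\lambda)([S_2]-[S_1])+a_3(\lambda)[S_2],$$
where the $a_j$ are sums of terms $\pm\lambda^{v_i}\langle n_i\rangle$ over three disjoint sets of indices. Put $b=a_2(1)$. The hypothesis on $[E]$ gives $a_1(1)=b-1$ and $a_3(1)=-b$.

We have $\langle l+n\rangle=\langle l\rangle+\lambda^l\langle n\rangle$ and $\langle l-n\rangle=\langle l\rangle-\lambda^{l-n}\langle n\rangle$. So the $v_i$ can be chosen one after another to make the sums telescope:
$$a_1=\langle b-1\rangle,\qquad a_2=\langle b\rangle,\qquad a_3=-\langle b\rangle.$$
Then $[M']\equiv-[S_1(v)]$ with $v=b-1$.

By (1.3) there is a morphism $RM'\to E$ which is a rational isomorphism. Let $A\in\mathcal C_{\rm tors}$ be its fiber. Both $[RM']$ and $[E]$ are combinations of the $[P_m]$, and they agree rationally. So $[A]=0$ in $G$. By (3.3) and (3.2), the morphism $A\to RM'$ is the realization of a morphism $M''\to M'$ with $M''\in\mathcal A_3$. Its cone $M$ satisfies $RM\cong E$ and $[M\oplus S_1(v)]\equiv0$.

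By (1.3.3), it remains to show that $\mathcal A_3$ is dense in $\mathcal A$. The two adjunctions in (3.2) give a composition $S_1\to S_m\to S_1$, whose pull-back by $p_m$ is the multiplication by $m$. By Morel's theorem [20],
$$\mathrm{End}(S_1)=GW(\mathbb C)\oplus W(\mathbb C)=\mathbb Z\oplus\mathbb Z/2.$$
On this group $p_m^*$ acts by $(1,m)$, so it is injective for $m$ odd. Hence the composition equals $m$ for $m=3,5$. Therefore any $M_1\in\mathcal A$ is a direct summand of $M_1\wedge(S_3\oplus S_5)\in\mathcal A_3$, as required.

## 4. Construction of Degenerations

**4.1. Cells.** We work with presheaves of spaces on the smooth affine $B$-schemes, and all pushouts of presheaves are homotopy pushouts. Attaching a *cell* of type $U$ means taking a pushout along $U\times\partial\Delta^j\to U\times\Delta^j$. A presheaf is *finite* if it is built from finitely many cells. By the mapping cylinder, any map between finite presheaves is equivalent to a finite sequence of cell attachments.

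By [3], Prop. 2.3.2 and Th. 3.3.2, the motivic homotopy category is the localization of these presheaves at a set of maps between finite presheaves. These maps are given by the $\mathbb A^1$-projections, the empty scheme and the affine Nisnevich squares.

Call a $B$-scheme *induced* if its structure map factors through $B_m$ for some $m\ge3$. Call a cell induced if its type is. Let $M$, $v$ be as in (3.5), and put
$$M^{(r)}=M\wedge S^{r+v}\wedge\mathbb G_m^{\wedge(r-v)}.$$
Then $RM^{(r)}\cong\Sigma^{2r}E$.

**4.2. Lemma.** *For $r\gg0$, we have $M^{(r)}\cong\Sigma^\infty\mathcal F$ for a pointed presheaf $\mathcal F$ obtained from $S^{r-1}\wedge\mathbb G_m^{\wedge r}$ by attaching finitely many induced cells.*

*Proof.* The object $M$ is the cone of the projection $\Sigma^{-1}(M\oplus S_1(v))\to\Sigma^{-1}S_1(v)$, whose source lies in $\mathcal A_3$. So there is a sequence
$$\Sigma^{-1}S_1(v)=M_0\to M_1\to\dots\to M_l=M,$$
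in which $M_i$ is the cone of a morphism $p_\sharp S\to M_{i-1}$. Here $p=p_m$ with $m\ge3$, and $S$ is a stable motivic sphere over $B_m$, both depending on $i$.

We prove the assertion for each $M_i$ by induction. It is clear for $M_0$. If it holds for $r$, it holds for $r+1$. Indeed, smashing with $S^1\wedge\mathbb G_m$ turns an induced cell into a pushout along $p_\sharp$ of a map between finite presheaves.

Suppose $M_{i-1}^{(r)}=\Sigma^\infty\mathcal F$. By adjunction and compactness, after increasing $r$, the attaching morphism is a map from an unstable sphere $S$ to the motivic localization of $p^*\mathcal F$. By the small object argument, this localization is a filtered colimit of finite presheaves $\mathcal G$ receiving a motivic equivalence from $p^*\mathcal F$. So the map factors through one of them.

Let $\mathcal G'$ be the cone of $S\to\mathcal G$. The pushout of
$$\mathcal F\leftarrow p_\sharp p^*\mathcal F\to p_\sharp\mathcal G'$$
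is obtained from $\mathcal F$ by attaching finitely many induced cells. Since $p_\sharp$ preserves motivic equivalences, its suspension spectrum is $M_i^{(r)}$.

**4.3. Lemma.** *Let $Q=\{\sum_{i=1}^rx_iy_i=1\}\subset\mathbb C^{2r}$, with $r$ as in (4.2). There is an affine $B$-scheme $Z$ of finite type, which is a union of closed subschemes $Z_0$ and $Z_1$, with the following properties.*

*(i) $Z_0\cong B\times Q\times\mathbb A^k$ for some $k$, and $Z_1$ is a finite union of induced closed subschemes.*

*(ii) For any $\Delta^*$, the infinite cyclic covering of $Z(\mathbb C)|_{\Delta^*}$ has reduced suspension spectrum $\Sigma^{2r}E$, compatibly with $T$.*

*Proof.* We glue affine simplices, in the spirit of the constructions in [15]. For a $B$-scheme $Z$, let $\operatorname{Sing}Z$ be the presheaf $U\mapsto\mathrm{Hom}_B(U\times\Delta^\bullet_{\rm alg},Z)$. Restricting to the real simplices, we see that a map $\mathcal F\to\operatorname{Sing}Z$ induces a map from the topological realization of $\mathcal F$ over $\Delta^*$ to $Z(\mathbb C)|_{\Delta^*}$. Say that $Z$ is a *model* of $\mathcal F$ if this is an equivalence for every $\Delta^*$. We construct a model satisfying (i) by induction on the cells in (4.2).

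The sphere $S^{r-1}\wedge\mathbb G_m^{\wedge r}$ is the join of $r$ copies of $\mathbb G_m$. It maps to $\operatorname{Sing}(B\times(\mathbb A^r\setminus0))$ by $(t_i,\xi_i)_i\mapsto(t_i\xi_i)_i$, where the $t_i$ are the barycentric coordinates. This is an equivalence on complex points. Since $Q\to\mathbb A^r\setminus0$ is a torsor under a vector bundle, it induces an equivalence on $\operatorname{Sing}$. So $B\times Q$ is a model of the sphere.

Let $Z'$ be a model of $\mathcal F'$, and let $\mathcal F$ be obtained from $\mathcal F'$ by attaching a cell of induced type $U$. The map $\partial\Delta^j\to(\operatorname{Sing}Z')(U)$ is represented by a simplicial map on a subdivision $\Gamma$ of $\partial\Delta^j$. Let $|\Gamma|$ be the union of the affine spans of the simplices of $\Gamma$, its vertices being placed at the standard basis vectors of an affine space. Its complex points have the homotopy type of $\Gamma$. The simplicial map is a morphism $a:U\times|\Gamma|\to Z'$.

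Let $c\Gamma$ be the cone on $\Gamma$, and choose a closed embedding $i:U\times|c\Gamma|\to\mathbb A^l$. Define
$$Z=(Z'\times\mathbb A^l)\sqcup_{U\times|\Gamma|}(U\times|c\Gamma|),$$
where $U\times|\Gamma|$ is embedded in the first term by $(a,i)$. This is a gluing along two closed embeddings. So $Z$ is affine of finite type, and its complex points form the homotopy pushout over every $\Delta^*$.

The projection $\operatorname{Sing}(Z'\times\mathbb A^l)\to\operatorname{Sing}Z'$ is an equivalence which takes $(a,i)$ to $a$. We thus get a map $\mathcal F\to\operatorname{Sing}Z$, and comparing the two pushouts shows that $Z$ is a model. Condition (i) holds with $Z_0=Z_0'\times\mathbb A^l$ and $Z_1=(Z_1'\times\mathbb A^l)\cup(U\times|c\Gamma|)$.

**4.4. Modification along $Z_0$.** The scheme $Z_0$ has sections over $B$, and these would give components of multiplicity $1$. We remove them without changing the homotopy type.

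Embed $Z$ in $B\times\mathbb C^n$, and identify schemes with their complex points. Put
$$Z_0(C)=Z_0\cap\{|x_i^3/u|\le C,\ |y_i^3u|\le C\ \text{ for all }i\}.$$
Rescaling $x$ and $y$ by $\delta^{\pm1/3}$ shows that, over any circle $|u|=\delta$, this is a fiberwise deformation retract of $Z_0$ for $C\ge C_0$. Here $C_0\ge1$ does not depend on $\delta$, and from now on $C\ge C_0$. In $B\times\mathbb C^n\times\mathbb C^n$, define
$$W_0(C)=(Z_0\times_BZ_1)\cup(Z_0(C)\times\mathbb C^n),\qquad W(C)=W_0(C)\cup\operatorname{diag}(Z_1).$$
Then:

(4.4.1) *The first projection $W(C)\to Z$ is a homotopy equivalence over each circle $|u|=\delta$.*

Indeed, the two parts of $W_0(C)$ meet in $Z_0(C)\times_BZ_1$, which is a deformation retract of the first part. So $W_0(C)$ is equivalent to the second part, and hence to $Z_0$. Moreover $W_0(C)$ meets $\operatorname{diag}(Z_1)$ in $\operatorname{diag}(Z_0\cap Z_1)$. All these sets are closed and semialgebraic, so (4.4.1) follows by gluing.

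**4.5. Proof of Theorem (0.5).** Let $z$ denote the coordinates of $\mathbb C^{2n}$. Splitting $Z_1$ into induced pieces, we can write
$$W(C)=\textstyle\bigcup_j\{\phi_j=0,\ |\psi_j|\le C\}.$$
Here $\phi_j$, $\psi_j$ are finite tuples in $\mathbb C[u^{\pm1},z]$, and we use the maximum norm. We may assume that, for each $j$, one of the following holds.

(A) $\phi_j$ contains $s^m-u$ for some $s\in\mathbb C[u^{\pm1},z]$ and some $m\ge3$.

(B) $\phi_j$ contains $\sum x_iy_i-1$, and $\psi_j$ contains all the $x_i^3/u$ and $y_i^3u$.

In (B), the functions $x_i$, $y_i$ have been extended from $Z_0$ to the ambient space. For integers $a,b\ge2$, put
$$D(C)=\textstyle\bigcup_j\{|u^{-b}\phi_j|\le C,\ |\psi_j|\le C,\ |u^az|\le C\}.$$

Over a fixed circle, $W(C)$ is homotopy equivalent to its intersection with a large polydisk. The resulting compact set keeps its homotopy type when the equations $\phi_j=0$ are relaxed to $|\phi_j|\le t$ for small $t$. So by (1.4.1) we can choose first $a$ and then $b$, independently of $C$, such that the maps
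$$Z\leftarrow W(C)\cap\{|u^az|\le C\}\to D(C)\tag{4.5.1}$$
are homotopy equivalences over $\{0<|u|\ll1\}$ for each $C$. They are compatible with increasing $C$.

Let $\theta_j$ be the tuple $(u^{-b}\phi_j,\psi_j,u^az)$. By Hironaka, we can blow up $\mathbb A^1\times\mathbb P^{2n}$ outside $B\times\mathbb C^{2n}$ to get a smooth variety on which $u=0$ has simple normal crossings and every entry of every $\theta_j$ is a morphism to $\mathbb P^1$. Let $X$ be the union over $j$ of the open sets where $\theta_j$ is finite. The sets
$$X_C=\textstyle\bigcup_j\{|\theta_j|\le C,\ |u|\le1\}\subset X$$
are compact, and their interiors cover $Y=X\cap\{u=0\}$. They coincide with $D(C)$ for $0<|u|\le1$. In particular $Y\ne\emptyset$. By (1.5.1), (4.5.1) and (4.3)(ii), the nearby fiber of $(X,u)$ has reduced suspension spectrum $\Sigma^{2r}E$.

It remains to check admissibility. Take a curve germ transversal to a component of $Y$ at a general point. The order $d$ of $u$ on it is the multiplicity of the component. Some $\theta_j$ is bounded on the curve.

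In case (A), we have $\operatorname{ord}(s^m-u)\ge bd>d$. So $d=m\operatorname{ord}s$.

In case (B), we have $3\operatorname{ord}x_i\ge d$ and $3\operatorname{ord}y_i\ge-d$ for all $i$. Since $\sum x_iy_i$ tends to $1$, both are equalities for some $i$. So $3$ divides $d$.

In either case $d\ge3$. This proves Theorem (0.5).

## 5. Proofs of Theorem (0.1) and the Corollaries

**5.1. Proof of (b) $\Rightarrow$ (a) in Theorem (0.1).** Assume first that $[K,T]\in G_3$. Let $E$ be the reduced suspension spectrum of $K$, and let $DE$ be its Spanier–Whitehead dual with the contragredient action. By (1.1),
$$[DE]=[E]=[K,T]-[P_1].$$
So Theorem (0.5) gives an admissible degeneration whose nearby fiber has reduced suspension spectrum $\Sigma^{2r}DE$. Theorem (0.4) then gives a polynomial $f$ with linear critical locus, such that the reduced suspension spectrum of $F_f$ is
$$\Sigma^{2N-2}D(\Sigma^{2r}DE)=\Sigma^{2N-2-2r}E,$$
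compatibly with $T$.

By the Freudenthal theorem, this stable equivalence and the homotopy expressing its compatibility with $T$ exist after $2l$ suspensions, for all $l\gg0$. By (1.1), these suspensions are realized by adding $2l$ squares to $f$. The critical locus remains linear.

If $[K,T]\in[P_2]+G_3$, we apply the first case to the twisted suspension of $(K,T)$, and add one more square. Together with (1.2), this proves Theorem (0.1).

**5.2. Proofs of Corollaries (0.2) and (0.3).** The necessity of the conditions in (0.2) follows from (1.2). Conversely, after an even shift we can realize each $H_j$ by a simply connected Moore space with a self-equivalence. We then apply Theorem (0.1) to the wedge of these spaces.

For rational coefficients, choose the lattices to be sums of modules $\Lambda/\Phi_d^n$. These have $c=0$, by Möbius inversion of $[P_m]=\sum_{d|m}[\Lambda/\Phi_d]$. To realize a single module, place it in two consecutive degrees, and place $P_1$ in another, odd, degree.

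The first assertion of (0.3) follows from (0.2), since the zeta function of $P_m$ is $1-t^m$. The second is the case $T=\mathrm{id}$ of Theorem (0.1). Indeed, in this case $L(T)=L(T^2)=\chi(K)$, and finite modules with trivial action have class zero in $G$.

**5.3. Remark.** The last two conditions in (0.1)(b) are not redundant. Four points permuted by two disjoint transpositions satisfy all the conditions except the one on $L(T^2)$. This condition also excludes some homotopy types altogether. For instance, no suspension of $S^2\vee S^4\vee S^6$ is a Milnor fiber, because $L(T^2)$ would be $4$ or $-2$ for any $T$.

Similarly, take a finite module with nonzero class, which exists by [17]. The wedge of its Moore space with an odd sphere carrying the identity satisfies all the conditions except $c(K,T)=0$.
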